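# Kronecker maximum likelihood is accurate down to its existence threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n$ samples of a $d_1\times\cdots\times d_k$ Gaussian tensor with Kronecker covariance, let $\Delta=n\prod_a d_a-\sum_a(d_a^2-1)$. Almost sure existence and uniqueness of the maximum likelihood estimator (MLE) requires $\Delta>0$. We prove that once $\Delta$ exceeds an absolute constant, the MLE of the $a$-th factor has Thompson error $O(d_a/\sqrt\Delta)$, with a matching lower bound whenever this quantity is at most one. Hence the MLE is minimax optimal for every factor as soon as $n\prod d_a\ge(1+\varepsilon)\sum d_a^2$. In particular, three $d\times d$ samples give an error bounded independently of $d$. The main step uses submodularity of the likelihood to amplify a single outlying eigenvalue of the MLE into a much less probable macroscopic event.

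## 1. Results

Let $X_1,\dots,X_n$ be independent with law $\mathcal N(0,\Theta^{-1})$, where $\Theta=\Theta_1\otimes\cdots\otimes\Theta_k$ has positive definite factors of sizes $d_1\ge\dots\ge d_k\ge2$. We normalize $\det\Theta_a=1$ for $a\ge2$, and likewise for the MLE $\hat\Theta$. Put
$$N=n\prod_a d_a,\qquad \Delta=N-\sum_a(d_a^2-1).$$
The Thompson distance is $d_{\rm op}(P,Q)=\|\log(P^{-1/2}QP^{-1/2})\|$. The Fisher–Rao distance $d_{\rm FR}$ uses $2^{-1/2}\|\cdot\|_F$ in place of the operator norm.

### Previous results

*Existence.* Derksen, Makam and Walter [DMW] determined when the MLE almost surely exists and is unique. This happens exactly when the generic tensor is stable under $\prod_a\mathrm{SL}_{d_a}$, which forces $\Delta>0$. Their method gives no error bounds.

*Accuracy.* Franks, Oliveira, Ramachandran and Walter [FORW] proved Fisher–Rao bounds for $N\ge Ck^2d_1^3$. For $k=2$ they proved Thompson bounds with logarithmic losses in both the threshold and the rate. He and Cheng [HC] answered their main open question by lowering the threshold to $N\ge Ck^2d_1^2$. In that range, the proof in [HC] gives Thompson error $O(d_a/\sqrt N)$ for the determinant-one factors. They also prove the minimax lower bound $c\min(1,d_a/\sqrt N)$.

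These accuracy proofs are perturbative: $C$ must be large enough that the whitened data are already nearly balanced. They do not cover a small number of square samples, or any case where $d_1^2$ is a sizeable fraction of $N$. We close the gap between existence and accuracy.

### New results

**Theorem 1.** *There are absolute constants $C,c>0$ such that the following holds whenever $\Delta\ge C$. For every $a$ and every $0\le u\le\sqrt\Delta$, with probability at least $1-Ce^{-cu}$ the MLE exists, is unique, and satisfies*
$$d_{\rm op}(\hat\Theta_a,\Theta_a)\le C\sqrt{\frac{d_a(d_a+u)}{\Delta}}.$$
*Conversely, $d_{\rm op}(\hat\Theta_a,\Theta_a)\ge c\min(1,d_a/\sqrt\Delta)$ with probability at least $1/2$.*

There is no other assumption on $n$, $k$, the dimensions or $\Theta$. Three consequences follow.

1. **An exact consistency criterion.** Along any sequence of models with $\Delta\ge C$, the estimator $\hat\Theta_a$ is consistent in $d_{\rm op}$ if and only if $d_a^2/\Delta\to0$.

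2. **The sharp sample threshold.** If $N\ge(1+\varepsilon)\sum d_a^2$ with $0<\varepsilon\le1$, then $\Delta\ge\varepsilon N/2$. Every factor is then estimated at the minimax rate, up to a factor $C/\sqrt\varepsilon$ independent of $k$. One cannot take $\varepsilon=0$: for two square matrix samples the MLE is not almost surely unique [DMW].

3. **Three samples suffice.** For $k=2$, $d_1=d_2=d$ and $n=3$, we have $C^{-1}\Theta\preceq\hat\Theta\preceq C\Theta$ with probability $1-Ce^{-cd}$. Equivalently, three independent Gaussian matrices have a doubly stochastic operator scaling with bounded condition numbers.

When $d_a^2\gg\Delta$ the MLE is inconsistent, and we do not determine the exact order of its error.

The proof also gives an algorithmic result. One *sweep* of the flip-flop algorithm maximizes the likelihood over the first factor and then over the second. Write $\kappa$ for the condition number.

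**Theorem 2.** *Let $k=2$, $\Delta\ge C$ and $\Lambda=N/\Delta$. With probability at least $1-Ce^{-c\sqrt\Delta}$, the following holds for every initial second factor $P_0$ and every $0<\eta<1$. Put $R=\log\kappa(\hat\Theta_2^{-1/2}P_0\hat\Theta_2^{-1/2})$. After*
$$C\Lambda\big[(1+R)\log(\Lambda d_2(1+R))+\log(1/\eta)\big]$$
*sweeps, the normalized second factor is within Fisher–Rao distance $\eta$ of $\hat\Theta_2$.*

For bounded $\Lambda$ this is logarithmic in the dimension. The bound in [FORW] for an arbitrary start is linear in $d_1$.

### Method and credit

Section 3 reduces to $2d_1^2\le N$ by a quantitative version of the castling transforms used in [DMW]. Section 4 adapts the localization argument of [HC]. Section 5 treats small $d_2^2/N$, using a dyadic decomposition in the style of Bilu and Linial [BL].

The core is Sections 6–8, where there is no small parameter. The comparison step there is a matrix analogue of Topkis's argument for submodular functions [T]. For matrix scaling, a convergence bound in the spirit of Theorem 2 appears in [He].

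**Conventions.** Constants $C,c$ may change from line to line. We write $\|A\|_1$ for the trace norm and $\|A\|_{(r)}$ for the sum of the $r$ largest singular values. For any unitarily invariant norm, the norm of $\log(P^{-1/2}QP^{-1/2})$ is a congruence-invariant metric, and it dominates the norm of $\log P-\log Q$ [B, Ch. 6]. For the trace norm we call this metric $\delta(P,Q)$. *Unimodular* means positive definite with determinant one.

We use the following standard facts [V].

- An $L$-Lipschitz function of a standard Gaussian vector has tails $2e^{-t^2/2L^2}$ about its mean. For a uniform orthonormal $p$-frame in $\mathbb R^M$, $p<M$, the tails are $2e^{-cMt^2/L^2}$.
- The singular values of an $M\times p$ Gaussian matrix lie within $\sqrt p+t$ of $\sqrt M$ with probability at least $1-2e^{-t^2/2}$.
- The unit sphere of $\mathbb R^q$ has a net of size at most $9^q$ on which $\max|x^TAx|\ge\|A\|/2$ for every symmetric $A$.

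## 2. The likelihood as a function of a subspace

By equivariance we take $\Theta=I$. Put $p=d_1$ and $M=N/p$. Arrange the data as an $M\times p$ standard Gaussian matrix $G$, where $\mathbb R^M=\mathbb R^n\otimes\mathbb R^{d_2}\otimes\cdots\otimes\mathbb R^{d_k}$. Its column span $W$ is uniformly distributed.

At $Q\otimes P_2\otimes\cdots\otimes P_k$, write $\mathbf P=I_n\otimes P_2\otimes\cdots\otimes P_k$. Twice the negative log-likelihood ratio is
$$f(Q,\mathbf P)=\operatorname{Tr}(QG^T\mathbf PG)-M\log\det Q-p\log\det\mathbf P-\|G\|_F^2 .$$

For any subspace $W$ with orthonormal basis $U$ and projection $\Pi_W$, put $\alpha=\dim W/M$. For arbitrary $\mathbf P\succ0$ and $\mathbf A$, define
$$\ell_W(\mathbf P)=\log\det(U^T\mathbf PU),\qquad F_W(\mathbf P)=\ell_W(\mathbf P)-\alpha\log\det\mathbf P,$$
$$\mathcal E_W(\mathbf A)=\|(I-\Pi_W)\mathbf A\Pi_W\|_F^2 .$$
The function $F_W$ is scale invariant and vanishes at $I$. The optimal $Q$ is $(G^T\mathbf PG/M)^{-1}$, and
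$$\min_Qf(Q,\mathbf P)=MF_W(\mathbf P)+\min_Qf(Q,I)\le MF_W(\mathbf P).\tag{1}$$
So $(\hat\Theta_a)_{a\ge2}$ minimizes $F_W$, and $\hat\Theta_1^{-1}=G^T\hat{\mathbf P}G/M$.

**Lemma 3.**

(a) *We have $F_W(g^T\mathbf Pg)=F_{gW}(\mathbf P)+F_W(g^Tg)$, and likewise for $\ell$. Also $F_{W^\perp}(\mathbf P^{-1})=F_W(\mathbf P)$, which we call duality.*

(b) *If $W\subset W'$ has codimension $s$, then $\ell_{W'}-\ell_W$ is increasing in $\mathbf P$, and its absolute value is at most $\|\log\mathbf P\|_{(s)}$.*

(c) *We have $\mathcal E_{gW}(\mathbf A)\le\kappa(g)^2\mathcal E_W(g^{-1}\mathbf Ag)$ and $\|\mathbf A\Pi_{gW}\|_F\le\kappa(g)\|g^{-1}\mathbf Ag\,\Pi_W\|_F$.*

(d) *For symmetric $\mathbf A$ and $W_t=e^{t\mathbf A/2}W$, the first two derivatives of $t\mapsto F_W(e^{t\mathbf A})$ are $\operatorname{Tr}((\Pi_{W_t}-\alpha I)\mathbf A)$ and $\mathcal E_{W_t}(\mathbf A)$. Hence $F_W$ is geodesically convex and 1-Lipschitz for $\delta$. If the spectrum of $\mathbf A$ has diameter at most $\omega$, then*
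$$\frac{\mathcal E_W(\mathbf A)}{2+\omega}\le F_W(e^{\mathbf A})-\operatorname{Tr}((\Pi_W-\alpha I)\mathbf A)\le\frac{e^\omega}2\,\mathcal E_W(\mathbf A).\tag{2}$$

*Proof.* Part (a) is a change of basis together with Jacobi's complementary minor identity.

In (b), the difference is the log-determinant of an $s\times s$ Schur complement. Schur complements are increasing, and the bound follows from interlacing.

Part (c) follows from the identities $\Pi_{gW}=g\Pi_Wg^{-1}\Pi_{gW}$ and $I-\Pi_{gW}=(I-\Pi_{gW})g(I-\Pi_W)g^{-1}$.

For (d), differentiate at $t=0$ and use (a). By (c), $\mathcal E_{W_t}(\mathbf A)$ is within a factor $e^{|t|\omega}$ of $\mathcal E_W(\mathbf A)$. Taylor's formula gives (2), since $\int_0^1(1-t)e^{-t\omega}dt\ge1/(2+\omega)$. ∎

## 3. Reduction by castling

Call a format $(n;d_1,\dots,d_k)$ *reduced* if $2d_1^2\le N$. Sections 4–8 prove the following.

**Proposition 4.** *In a reduced format with $\Delta\ge C$, for every $a$ and $0\le u\le\sqrt N$, with probability at least $1-Ce^{-cu}$ the MLE exists uniquely and $\|\log\hat\Theta_a\|\le C\sqrt{d_a(d_a+u)/N}$.*

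For $k=1$ this is the standard singular value bound. For $k\ge2$ put
$$m=\frac N{d_1d_2},\qquad\gamma=\frac{d_2^2}N\le\frac1m\le2^{2-k}.$$
The integer $m$ is at least 3, because $m\le2$ gives $\Delta\le2$. Since $k\gamma^{1/4}\le C$ and $k\le\log_2N$, Proposition 4 with $u=\sqrt N$ gives
$$\sum_a\log\kappa(\hat\Theta_a)\le C_0\quad\text{with probability at least }1-Ce^{-c\sqrt N}.\tag{3}$$

**Proof of the upper bound in Theorem 1.** Suppose the format is not reduced, so $p>M/2$. Put $p'=M-p$, which is positive since $pp'\ge\Delta-1$. Replacing $d_1$ by $p'$ preserves $\Delta$ and lowers $N$ to $N'=Mp'$.

The subspace $W^\perp$ is uniform of dimension $p'$. By duality, $(\hat\Theta_a^{-1})_{a\ge2}$ has the same joint law, up to scalars, as the corresponding MLE factors in the new format. This includes existence and uniqueness.

Reorder, discard any dimension equal to one, and repeat until the format is reduced or has no modes. Call a mode *touched* if it is replaced somewhere in the remaining chain. We show by backward induction that, with probability $1-Ce^{-c\sqrt\Delta}$:

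- the MLE exists uniquely;
- the values $\log\kappa(\hat\Theta_a)$ of the untouched modes sum to at most $C_0$;
- each touched mode has $\log\kappa(\hat\Theta_a)\le Kd_a/\sqrt\Delta$, for an absolute constant $K$.

The base case is (3). For the inductive step put $x=d_1/\sqrt\Delta\ge2^{-1/2}$. Rudelson and Vershynin [RV] prove
$$\Pr\big[\sigma_{\min}(G)\le t(\sqrt M-\sqrt{p-1})\big]\le(Ct)^{p'+1}+e^{-cM}.$$
Take $t=e^{-x}/C$. We have $\sqrt M-\sqrt{p-1}\ge p'/(2\sqrt M)$, $M/p'\le4x^2$, $xp'\ge\sqrt{N'}/2$ and $M\ge\sqrt{N'}$. Thus $\|\log(G^TG/M)\|\le Cx$ outside probability $Ce^{-c\sqrt{N'}}$. The sizes $N'$ along the chain are distinct integers at least $\Delta$, so these failure probabilities sum to at most $Ce^{-c\sqrt\Delta}$.

Next, $d_2<2d_1/m\le\frac23d_1$. Also $\sum_{a\ge3}d_a\le\sqrt M\log_2M\le d_1/12$, because $M\ge\sqrt\Delta$ is large. The formula for $\hat\Theta_1$ now gives
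$$\log\kappa(\hat\Theta_1)\le\log\kappa(G^TG)+\sum_{a\ge2}\log\kappa(\hat\Theta_a)\le Cx+C_0+\tfrac34Kx\le Kx$$
for $K$ large. This completes the induction.

For unimodular $P$ we have $\|\log P\|\le\log\kappa(P)$. This proves the bound for touched modes $a\ge2$, and the same computation gives $\|\log\hat\Theta_1\|\le Kx$. For untouched modes, apply Proposition 4 in the final format, whose size is at least $\Delta$. ∎

**Proof of the lower bound.** We first show that in any format of the chain, conditionally on unique existence, $\log\kappa(\hat\Theta_a)\ge cd_a/\sqrt N$ with probability at least $3/4$.

Flatten along mode $a$ and condition on the column span, which determines the other factors up to scalars. Then $\hat\Theta_a^{-1}$ has, up to a scalar, the spectrum of $\Sigma^{-1}Z^TZ$. Here $\Sigma\succ0$ is fixed and $Z$ is a $\nu\times d_a$ Gaussian matrix with $\nu=N/d_a$.

The vector $v=\Sigma^{-1}e_1$ is $\Sigma$-orthogonal to $e_2,\dots,e_{d_a}$, and $v_1>0$. Let $\phi$ be the angle between $Zv$ and the span of the last $d_a-1$ columns of $Z$. Wielandt's inequality gives $\cos\phi\le\frac{\kappa-1}{\kappa+1}\le\log\kappa$, where $\kappa=\kappa(\hat\Theta_a)$. Given those columns, $\cot^2\phi$ is a noncentral $\chi^2_{d_a-1}$ divided by an independent $\chi^2_{\nu-d_a+1}$. So $\cos^2\phi\ge cd_a/\nu$ with probability at least $3/4$, as claimed.

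For a touched mode, apply this just before the mode is first replaced, when $d_a^2>N/2$. For an untouched mode, apply it in the final format. There $\sum_b d_b^2\le N/2+N/3+N^{2/3}\log_2N$, so $N\le7\Delta$. Finally, $d_{\rm op}\ge\frac12\log\kappa$, and unique existence has probability at least $3/4$. ∎

From now on the format is reduced, so $\alpha\le1/2$. Also $k\ge2$ and $N$ is large.

## 4. From curvature to rates

Write $A^{[a]}$ for $A$ acting on mode $a$ of $\mathbb R^M$. Let $\mathfrak g$ consist of the sums $\mathbf A=\sum_{a\ge2}A_a^{[a]}$ with each $A_a$ traceless, and let $\mathfrak p$ be its symmetric part. Then $\|\mathbf A\|_F^2=\sum_a(M/d_a)\|A_a\|_F^2$.

Given radii with $\sum_aR_a\le R$, let $\mathcal B$ be the set of $\mathbf P=I_n\otimes P_2\otimes\cdots\otimes P_k$ with $P_a$ unimodular and $\|\log P_a\|\le R_a$. This set is compact and geodesically convex.

Given $\lambda>0$, let $\Omega$ be the event that $G/\sqrt M$ has all singular values in $[1/5,2]$ and that
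$$\lambda\alpha\|\mathbf A\|_F^2\le\mathcal E_V(\mathbf A)\le\|\mathbf A\Pi_V\|_F^2\le\lambda^{-1}\alpha\|\mathbf A\|_F^2\tag{4}$$
for all $\mathbf A\in\mathfrak p$ and all $V=\mathbf P^{1/2}W$ with $\mathbf P\in\mathcal B$.

On $\Omega$, the function $F_W$ has a unique minimizer $\tilde{\mathbf P}$ in $\mathcal B$. Put $H_a=\log\tilde P_a$ for $a\ge2$. Let $H_1$ be the traceless part of $\log\tilde\Sigma$, where $\tilde\Sigma=G^T\tilde{\mathbf P}G/M$.

**Lemma 5.** *If $\Pr(\Omega)\ge1/2$, then for all $a$ and $u\ge0$,*
$$\Pr\Big[\Omega,\ \|H_a\|>C_{\lambda,R}\sqrt{d_a(d_a+u)/N}\Big]\le e^{-u}.$$

*Proof.* Take $G,G'\in\Omega$, with spans $W,W'$ and constrained minimizers $g^2$ and $ge^{\mathbf A}g$, where $g\succ0$ and $\mathbf A\in\mathfrak p$. Along $ge^{t\mathbf A}g$, the derivative of $F_W$ is nonnegative at $t=0$, and that of $F_{W'}$ is nonpositive at $t=1$. The lower bound in (4), used only for $W'$, therefore gives
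$$\lambda\alpha\|\mathbf A\|_F^2\le\operatorname{Tr}\big((\Pi-\Pi')\mathbf A\big),\qquad\Pi=\Pi_{gW},\quad\Pi'=\Pi_{gW'}.\tag{5}$$

Write $\Pi-\Pi'=\Pi(\Pi-\Pi')+(\Pi-\Pi')\Pi'$. By (4), the right side of (5) is at most $C\sqrt\alpha\,\|\mathbf A\|_F\|\Pi-\Pi'\|_F$. Moreover,
$$\|\Pi-\Pi'\|_F=\sqrt2\,\|(I-\Pi')\Pi\|_F\le C\|G-G'\|_F/\sqrt M .$$
Thus $\|\mathbf A\|_F\le C\|G-G'\|_F/\sqrt p$. It follows that for $a\ge2$, the map $G\mapsto H_a$ is $C\sqrt{d_a/N}$-Lipschitz on $\Omega$ in Frobenius norm.

The same holds for $a=1$. Indeed, $\tilde\Sigma$ has spectrum in $[c,C]$, and
$$\|\tilde\Sigma-\tilde\Sigma'\|_F\le C\|G-G'\|_F/\sqrt M+C\|\mathbf A\Pi\|_F\le C\|G-G'\|_F/\sqrt M .$$

The event $\Omega$ is $O(d_a)$-invariant, and $H_a$ is equivariant and traceless. Hence $\mathbb E[H_a\mid\Omega]=0$. For a unit vector $x$, extend $x^TH_ax$ to all $G$ with the same Lipschitz constant $L$. The extension has variance at most $L^2$ and conditional mean zero on $\Omega$, so its mean is at most $\sqrt2L$ in absolute value. Gaussian concentration and a net finish the proof. ∎

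**Proposition 4 now reduces to the following claim,** for some absolute constants $\lambda$ and $R$.

> $(*)$ With probability at least $1-Ce^{-c\sqrt N}$, the event $\Omega$ holds and $\|H_a\|<R_a$ for all $a\ge2$.

On this event $\tilde{\mathbf P}$ is an interior minimizer with positive Hessian. By convexity it is the unique global minimizer. Lemma 5 then bounds everything except the scalar
$$\tfrac1p\log\det\tilde\Sigma=\tfrac1p\log\det(G^TG/M)+\tfrac1pF_W(\tilde{\mathbf P}).$$
The first term is $O(\sqrt{(p+u)/M})$ outside probability $2e^{-u}$. For the second, expand $F_W(I)=0$ around the minimizer using (4), and apply Lemma 5 with $u+\log k$:
$$\tfrac1p|F_W(\tilde{\mathbf P})|\le C\sum_{a\ge2}\|H_a\|^2\le Ck^2\,\frac{d_2(d_2+u)}N\le C\sqrt{\frac{d_2(d_2+u)}N}.$$
The last step uses $u\le\sqrt N$ and $k^2\gamma^{1/4}\le C$.

## 5. The case of small $\gamma$

**Lemma 6.** *If $\gamma\le\gamma_0$, a small absolute constant, then with probability at least $1-e^{-\sqrt N}$,*
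$$\tfrac15\alpha\|\mathbf A\|_F^2\le\mathcal E_W(\mathbf A)\le\|\mathbf A\Pi_W\|_F^2\le2\alpha\|\mathbf A\|_F^2\qquad\text{for all }\mathbf A\in\mathfrak g .$$

*Proof.* Let $U$ be a uniform frame of $W$. Define the bilinear forms
$$T_1(\mathbf A,\mathbf B)=\tfrac1p\langle\mathbf AU,\mathbf BU\rangle,\qquad T_2(\mathbf A,\mathbf B)=\tfrac1p\langle U^T\mathbf AU,U^T\mathbf BU\rangle .$$
Then $\mathcal E_W(\mathbf A)=p\,(T_1-T_2)(\mathbf A,\mathbf A)$ and $\mathbb ET_1(\mathbf A,\mathbf A)=\|\mathbf A\|_F^2/M$.

For traceless $\mathbf A$, an off-diagonal entry of $U^T\mathbf AU$ has second moment at most $\|\mathbf A\|_F^2/(M(M-1))$, and a diagonal entry has at most twice that. So $\mathbb ET_2(\mathbf A,\mathbf A)\le\frac{p+1}{M-1}\|\mathbf A\|_F^2/M\le0.6\|\mathbf A\|_F^2/M$. It remains to bound both centered forms by $0.1\|\mathbf A\|_F^2/M$.

An *atom of size $x$* is a matrix $A^{[a]}$, $a\ge2$, with $\operatorname{rank}A\le xd_a$ and $\|A\|\le x^{-1/2}$, where $xd_a\le d_a$ is a power of two. We claim that, with the stated probability, all pairs of atoms of sizes $x\ge y$ satisfy
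$$|(T_i-\mathbb ET_i)(\mathbf A,\mathbf B)|\le C\min\big(\gamma^{1/4},\sqrt{y/x}\big).\tag{6}$$

First suppose $y\ge\sqrt\gamma\,x$. The function $U\mapsto T_i(\mathbf A\pm\mathbf B,\mathbf A\pm\mathbf B)^{1/2}$ is $4/\sqrt{py}$-Lipschitz and has second moment at most 4. By concentration and polarization, for any constant $K$, a fixed pair deviates by more than $C_K\gamma^{1/4}$ with probability at most $4e^{-KNy\sqrt\gamma}$. Note that $Ny\sqrt\gamma\ge\max(xd_2^2,\sqrt N)$.

Write each atom as $x^{-1/2}(YZ^T)^{[a]}$, with $Y,Z$ contractions of size $d_a\times xd_a$. The centered form is then 4-linear, so $1/8$-nets determine its supremum up to a factor 2. Their product has size $e^{Cxd_2^2}$. A union bound over nets, modes and sizes gives the bound $C\gamma^{1/4}$ for all pairs with $y\ge\sqrt\gamma\,x$.

For a unit vector $v\in\mathbb R^{d_b}$, let $U_v$ be the contraction of $U$ with $v$ in mode $b$. The bound just proved, applied to the atom $\sqrt{d_b}\,(vv^T)^{[b]}$, gives $\|U_v\|_F^2\le2p/d_b$. Expand $B$ in its singular value decomposition and use $U^T(vw^T)^{[b]}U=U_v^TU_w$. Cauchy–Schwarz yields
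$$|T_i(A^{[a]},B^{[b]})|\le2\|A\|\,\|B\|_1/d_b ,$$
and the same bound holds for $\mathbb ET_i$. For atoms the right side is at most $2\sqrt{y/x}$. This proves (6).

Finally, group the singular values of $A_a$ by index in the ranges $[2^j,2^{j+1})$. This writes $A_a^{[a]}$ as a combination of atoms of sizes $2^j/d_a$, with squared coefficients summing to at most $2\|A_a\|_F^2/d_a$. By (6) and Schur's test, each centered form is at most $Ck\gamma^{1/4}\log(1/\gamma)\,\|\mathbf A\|_F^2/M$. Since $k\le2+\log_2(1/\gamma)$, this is small enough. ∎

Take $R_a=1/k$. Conjugation by $\mathbf P^{1/2}$, for $\mathbf P\in\mathcal B$, preserves $\mathfrak g$ and distorts norms by a bounded factor. So Lemmas 6 and 3(c) give (4) with an absolute $\lambda$. Lemma 5 with $u=\sqrt N$ gives $\|H_a\|\le C\gamma^{1/4}<1/k$, after decreasing $\gamma_0$. This proves $(*)$ for $\gamma\le\gamma_0$.

## 6. Submodularity and coercivity

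Now let $\gamma>\gamma_0$ and put $d=d_2$. Then
$$3\le m\le1/\gamma_0,\qquad\mathbb R^M=\mathbb R^m\otimes\mathbb R^d,\qquad N\asymp d^2 .$$
Since $m$ takes finitely many values, constants may depend on it.

We allow subspaces of any dimension $p\in[0.9d,\,M-0.9d]$. For a $d\times d$ matrix $P$ we abbreviate $\ell_W(P)=\ell_W(I_m\otimes P)$ and
$$F_W(P)=F_W(I_m\otimes P)=\ell_W(P)-\tfrac pd\log\det P .$$

Given $P,Q\succ0$, write $P=g^Tg$ and $Q=g^TDg$ with $D$ diagonal. Define
$$P\wedge Q=g^T\min(D,I)g,\qquad P\vee Q=g^T\max(D,I)g .$$
These are common lower and upper bounds of $P$ and $Q$. Their sum is $P+Q$, the product of their determinants is $\det P\det Q$, and $\delta(P,P\wedge Q)\le\delta(P,Q)$.

**Lemma 7 (submodularity).** $F_W(P\wedge Q)+F_W(P\vee Q)\le F_W(P)+F_W(Q)$.

*Proof.* For $Y\succeq0$, the ratio $\det(X+Y)/\det X=\det(I+Y^{1/2}X^{-1}Y^{1/2})$ is decreasing in $X\succ0$. The map $P\mapsto U^T(I\otimes P)U$ is linear and positive, so
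$$P\mapsto\ell_W(P+Y)-\ell_W(P)\ \text{ is decreasing for each }Y\succeq0.\tag{7}$$
Compare its values at $P\wedge Q$ and at $P$, with $Y=Q-P\wedge Q$. The $\log\det$ terms cancel. ∎

Put $\rho=1/(25m)$. For an integer $1\le s\le\rho d$, call $W$ **$s$-good**, with constants $c_1,C_1$, if the following hold.

- **(G1)** $F_W(\mathbf P)\ge c_1\|\log\mathbf P\|_1-C_1d$ for all $\mathbf P=B\otimes P$ with $B,P$ unimodular.
- **(G2)** $F_W(P)\ge c_1\|\log P\|_1-C_1\max(r,s)$ whenever $\log P$ is positive or negative semidefinite of rank $r\le\rho d$.

By duality, $W$ is $s$-good if and only if $W^\perp$ is.

**Lemma 8.** *For each $K\ge1$ there are $c_1,C_1$ such that, for every $s$, a uniform subspace is $s$-good with probability at least $1-e^{-Ksd}$.*

*Proof of (G1).* By duality assume $p\le M/2$. For $b\in\mathbb R^q$ put $\Gamma(b)=q^{-2}\sum_{i,j}|b_i-b_j|$. In terms of log-eigenvalues $b$ and Haar-distributed eigenvectors, the congruence-invariant measure $\mu$ on $q\times q$ positive definite matrices has density
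$$\prod_{i<j}2\Big|\sinh\frac{b_i-b_j}2\Big|\le e^{q^2\Gamma(b)/4}.$$
Every unit Thompson ball has measure at least $\int_{[-1,1]^q}\prod_{i<j}|b_i-b_j|\,db\ge e^{-Cq^2}$, by Jensen's inequality.

On the unit ball about its minimizer, $f(\cdot,\mathbf P)$ exceeds its minimum by at most $Mp$. So (1) gives
$$e^{-MF_W(\mathbf P)/4}\le e^{Cd^2}\int e^{-f(Q,\mathbf P)/4}\,d\mu(Q).$$
Let $h$ and $b$ be the log-eigenvalues of $\mathbf P$ and $Q^{-1}$. A Gaussian integral gives
$$\mathbb Ee^{-f/4}=\prod_{i,j}\cosh\Big(\frac{h_i-b_j}2\Big)^{-1/2}\le2^{Mp/2}\exp\Big(-\frac14\sum_{i,j}|h_i-b_j|\Big).$$
If $\xi,\zeta$ are the empirical distribution functions of $h,b$, then
$$\frac1{Mp}\sum_{i,j}|h_i-b_j|=\frac{\Gamma(h)+\Gamma(b)}2+\int(\xi-\zeta)^2 .$$

Since $M\ge2p$, the $\Gamma(b)$ term cancels the density of $\mu$. Integrating only outside $[-\|h\|_\infty,\|h\|_\infty]$ shows that $\frac{Mp}4\int(\xi-\zeta)^2\ge\frac12\sum_j(|b_j|-\|h\|_\infty)_+$. Therefore
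$$\mathbb Ee^{-MF_W(\mathbf P)/4}\le e^{Cd^2}(2\|h\|_\infty+4)^p\,e^{-Mp\,\Gamma(h)/8}.$$

Now let $\mathcal I$ be the integral of $\exp\big(-\frac M4(F_W(B\otimes P)-c_1\|h\|_1)\big)$ against $d\mu(B)\,d\mu(P)$, over the region where each factor has mean log-eigenvalue in $[-1,1]$.

On this region $\|h\|_\infty\le\|h\|_1\le M(\Gamma(h)+2)$. By Jensen's inequality, $\Gamma(h)$ is at least the value of $\Gamma$ for either factor. So the joint density is at most $e^{(d^2+m^2)\Gamma(h)/4}$.

Because $m\ge3$, we have $Mp/8\ge0.33d^2$, which exceeds $d^2/4$. For small $c_1$ and large $d$, the expected integrand times the density is therefore at most $e^{Cd^2-d^2\Gamma(h)/20}$. Hence $\mathbb E\mathcal I\le e^{Cd^2}$.

If (G1) fails at $(B,P)$, integrating over the unit balls about $B$ and $P$ gives $\mathcal I\ge e^{C_1Md/4-Cd^2}$. For $C_1$ large, Markov's inequality bounds the probability of this by $\frac12e^{-Kd^2}$.

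*Proof of (G2).* By duality it suffices to treat $P=I+ZZ^T$, with $Z\in\mathbb R^{d\times r}$ and $s\le r\le\rho d$.

Fix $Z$. Let $J\preceq I$ be the compression of $\Pi_W$ to a fixed $mr$-dimensional space containing the range of $I_m\otimes Z$. Let $\mathbf P_1$ be the restriction of $I_m\otimes P$ to that space. Then
$$e^{\ell_W(P)}=\det(I-J+J^{1/2}\mathbf P_1J^{1/2})\ge\det J\cdot(\det P)^m .$$

The variable $\det J$ has Wilks' distribution: it is a product of independent $\mathrm{Beta}(\frac{p-i+1}2,\frac{M-p}2)$ variables, $1\le i\le mr$ [M]. Here $mr\le p/20$. For $\beta=0.45p$, the beta integrals give $\mathbb E(\det J)^{-\beta}\le e^{Crd}$. Since $\beta(m-p/d)\ge0.85d$,
$$\mathbb Ee^{-\beta F_W(P)}\le e^{Crd}(\det P)^{-0.85d}.\tag{8}$$

To cover all $P$, take $Z$ with orthogonal columns $z_j$. Put $\nu_j=\lceil\log(1+|z_j|^2)\rceil$ and $\nu=\sum_j\nu_j$. Round each $z_j$ to a fixed 1-net of the ball of radius $e^{\nu_j/2}$.

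The map $Z\mapsto\log\det(I+ZZ^T)$ is 1-Lipschitz in trace norm. So rounding changes $\log\det P$ by at most $r$, and $F_W(P)$ by at most $2mr$. For each sequence $(\nu_j)$ we obtain at most $3^{rd}e^{d\nu/2}$ matrices $P'$, all with $\log\det P'\ge\nu-2r$.

Choose $c_1$ with $\beta c_1\le d/10$. By (8), the probability that some $P'$ has $F_W(P')<c_1\nu-C'r$ is at most
$$\sum_{(\nu_j)}e^{Crd-d\nu/4-\beta C'r}\le\tfrac18e^{-Krd}$$
for $C'$ large. Sum over $r\ge s$ and both signs. ∎

By (G1), the function $P\mapsto F_W(P)$ attains its minimum, which is at most zero. Define the *excess* $\operatorname{ex}_W(P)=F_W(P)-\min_{P'}F_W(P')$.

**Lemma 9.** *Let $W$ be $s$-good. Let $P$ be unimodular with $\operatorname{ex}_W(P)\le d$, and let $\hat P$ be a unimodular minimizer.*

(a) *For $s\le r\le d$, we have $\|\log P\|_{(r)}\le C\big(\operatorname{ex}_W(P)+r\log(2d/r)\big)$.*

(b) *If $\max(s,\operatorname{ex}_W(P))\le\theta d$, then $\delta(P,\hat P)\le C\theta^cd$.*

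*Proof.* (a) Let $h_i$ be the log-eigenvalues of $P$ and put $\psi(\tau)=\sum_i(h_i-\tau)_+$. By (G1), $\|h\|_1\le Cd$. So for $\tau$ above a constant, $-\psi'(\tau)=\#\{i:h_i>\tau\}\le\rho d$.

Lemma 7 gives $F_W(P\vee e^\tau I)\le\operatorname{ex}_W(P)$. Applying (G2) to $e^{-\tau}(P\vee e^\tau I)$ yields
$$c_1\psi\le\operatorname{ex}_W(P)+C_1s-C_1\psi' .$$
Hence $\psi(\tau)\le C(\operatorname{ex}_W(P)+s+de^{-c\tau})$. The lower tail is symmetric. Now $\|\log P\|_{(r)}$ is at most $r\tau$ plus the two tails. Take $\tau=C\log(2d/r)$.

(b) By (G1) we may assume $\theta$ is small. Put $g=\hat P^{1/2}$, $V=(I\otimes g)W$ and
$$\varphi(A)=F_V(e^A)=\operatorname{ex}_W(ge^Ag).$$
The linear term in (2) vanishes for $\varphi$. Let $r$ be an integer in $[\theta d,d/2]$. By (a) and the triangle inequality,
$$\operatorname{Tr}A=0,\ \ \varphi(A)\le r\quad\Longrightarrow\quad\|A\|_{(r)}\le C_2r\log(2d/r).\tag{9}$$

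Write $P=ge^Ag$. Let $a_-$ and $a_+$ be the $r$-th smallest and $r$-th largest eigenvalues of $A$, and put $\sigma=a_+-a_-$. If $\sigma>0$, let $\sigma A_0$ be $A$ with its eigenvalues clipped to $[a_-,a_+]$. By Lemma 7, clipping does not increase $\varphi$. Convexity and (2) then give
$$\min(\sigma,1)^2\,\mathcal E_V(I\otimes A_0)\le3\theta d .$$

The matrix $A_0$ has at least $r$ eigenvalues at each end of an interval of length one. So the traceless part of $tA_0$ has $(r)$-norm at least $rt/2$. For $t=3C_2\log(2d/r)$, (9) and (2) force
$$r<\varphi(tA_0)\le t^2e^t\,\mathcal E_V(I\otimes A_0).$$

Thus $\min(\sigma,1)^2\le\theta(2d/r)^{C_3}$ for some $C_3\ge1$. Choosing $r=\lceil2\theta^{1/(2C_3)}d\rceil$ gives $\sigma\le\theta^{1/4}$. Since $A$ is traceless, (9) yields
$$\|A\|_1\le2\|A-a_-I\|_1\le2d\sigma+8\|A\|_{(r)}\le C\theta^cd.\qquad∎$$

## 7. There are no outliers

Lemma 9(a) only gives $\|\log\hat P\|=O(\log d)$. To remove the logarithm, suppose a single data column creates an outlier with non-negligible probability. We add a linear number of such columns and merge their minimizers along a binary tree. The result has a linear number of outliers, which coercivity forbids.

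**Proposition 10.** *Let $W$ be uniform of dimension $p\in[d,M-d]$. With probability at least $1-Ce^{-cd}$, every unimodular minimizer of $P\mapsto F_W(P)$ satisfies $\|\log P\|\le R_0$, where $R_0$ is a constant.*

*Proof.* Let $W_0$ be uniform of dimension $p-1$, and let $y$ be an independent standard Gaussian vector. Put
$$q_P(y)=\min_{w\in W_0}(y-w)^T(I\otimes P)(y-w).$$
Call $y$ *bad* if some unimodular minimizer $P$ of $F_{W_0+\mathbb Ry}$ has $q_P(y)\le e^{-L}M$. Let $K_0=3m$. We claim that for a large constant $L$,
$$\Pr[y\text{ is bad}]\le2e^{-K_0d}.\tag{10}$$
Suppose not. No constant in Steps 1–3 depends on $L$.

**Step 1: many bad columns.** With probability at least $e^{-K_0d}$, the subspace $W_0$ satisfies $\Pr[y\text{ bad}\mid W_0]\ge e^{-K_0d}$. Sample $W_0$ conditioned on this event. Then sample $y_1,\dots,y_r$ independently, each conditioned on being bad. Here $r\in(\theta_0d/2,\theta_0d]$ is a power of two, and $\theta_0\le\rho$ is a small constant chosen in Step 2.

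For $S\subset[r]$ put $W_S=W_0+\operatorname{span}(y_i:i\in S)$. We use the subscript $S$ in place of $W_S$.

For nonempty $S$, the law of $(W_0,(y_i)_{i\in S})$ has density at most $e^{2K_0|S|d}$ with respect to the unconditioned law. Apply Lemma 8 with $K=2K_0+1$. Then $W_S$ fails to be $|S|$-good with probability at most $e^{-d}$.

Likewise, a $\chi^2$ small-ball bound gives
$$\Pr\big[\operatorname{dist}(y_i,W_{[i-1]})^2<\eta M\big]\le e^{K_0d}(C\eta)^{0.45d}\le e^{-d}$$
for a small constant $\eta$.

There are fewer than $2r$ dyadic intervals in $[r]$. So we can fix an outcome in which $W_S$ is $|S|$-good for every dyadic interval $S$, and all $r$ squared distances are at least $\eta M$. Let $P_i$ witness that $y_i$ is bad.

**Step 2: merging.** Put $v(P)=-\frac1d\log\det P$. For $S\subset T$,
$$F_T=F_S+(\ell_T-\ell_S)+|T\setminus S|\,v,$$
and the middle term is increasing by Lemma 3(b). Together with Lemma 7, this gives for all $Y,Q\succ0$
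$$\begin{aligned}F_T(Y\wedge Q)-F_T(Y)&\le F_T(Q)-F_T(Y\vee Q)\\&\le\operatorname{ex}_S(Q)+|T\setminus S|\,\big(v(Y\wedge Q)-v(Y)\big).\end{aligned}\tag{11}$$

For each dyadic interval $S$ of length $2^j$, we construct a unimodular $Q_S$ such that
$$Q_S\preceq e^{b_j}P_i\quad(i\in S),\qquad\operatorname{ex}_S(Q_S)\le b_j|S|,\qquad b_j\le1.\tag{12}$$
Start with $Q_{\{i\}}=P_i$ and $b_0=0$.

Let $T$ have length $s=2^{j+1}$ and halves $S,S'$. Let $\hat P$ be a unimodular minimizer of $F_T$. By Lemma 9(a), both $\log Q_S$ and $\log\hat P$ have $(s)$-norm at most $Cs\log(2d/s)$. By Lemma 3(b), $|F_T-F_S|\le Cs\log(2d/s)$ at both points. Therefore
$$\operatorname{ex}_T(Q_S)\le\operatorname{ex}_S(Q_S)+Cs\log(2d/s)\le\sqrt{sd},$$
if $\theta_0$ is small. Lemma 9(b) gives $\delta(Q_S,\hat P)\le C(s/d)^cd$. The same holds for $S'$.

Put $Y=(\hat P\wedge Q_S)\wedge Q_{S'}$ and $\sigma=v(Y)\ge0$. The triangle inequality gives
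$$d\sigma\le\delta(\hat P,Y)\le2\delta(\hat P,Q_S)+\delta(\hat P,Q_{S'})\le C_4(s/d)^cd .$$
Applying (11) twice gives the sharper excess bound
$$\operatorname{ex}_T(Y)\le\operatorname{ex}_S(Q_S)+\operatorname{ex}_{S'}(Q_{S'})+\tfrac s2\sigma\le(b_j+\sigma)s .$$

So $Q_T=e^\sigma Y$ satisfies the first two conditions of (12) with $b_{j+1}=b_j+C_4(2^{j+1}/d)^c$. These increments form a geometric series with sum at most $C\theta_0^c$. Choose $\theta_0$ so that this sum is at most 1. The induction then reaches $Q=Q_{[r]}$.

**Step 3: the contradiction.** By (12), $q_Q(y_i)\le e^{1-L}M$ for every $i$. By (12) and (G1), $\|\log Q\|_1\le Cd$.

Compute the Gram determinant of $y_1,\dots,y_r$ modulo $W_0$ in the metric $I\otimes Q$. Hadamard's inequality and Lemma 3(b) give
$$(e^{1-L}M)^r\ \ge\ e^{\ell_{[r]}(Q)-\ell_{W_0}(Q)}\prod_i\operatorname{dist}(y_i,W_{[i-1]})^2\ \ge\ e^{-Cd}(\eta M)^r .$$
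Thus $L\le1+\log(1/\eta)+2C/\theta_0$. Any larger $L$ gives a contradiction, which proves (10).

**Step 4: conclusion.** Let $W$ be the span of a Gaussian $M\times p$ matrix $G$. For a unit vector $x\in\mathbb R^p$, take $W_0=G(x^\perp)$ and $y=Gx$. With $\mathbf P=I\otimes P$,
$$x^T(G^T\mathbf PG)^{-1}x=1/q_P(y).$$
Apply (10) on a net of size $9^p\le e^{2.2md}$. With probability at least $1-2e^{-cd}$, every unimodular minimizer satisfies $\|(G^T\mathbf PG)^{-1}\|\le2e^L/M$.

The stationarity equation is
$$\tfrac pd\,P^{-1}=\operatorname{Tr}_{\mathbb R^m}\big[G(G^T\mathbf PG)^{-1}G^T\big].$$
Since $\|G\|\le3\sqrt M$ with probability at least $1-2e^{-cd}$, we obtain $P^{-1}\preceq CI$. The same argument for $W^\perp$ gives $P\preceq CI$, by duality. ∎

## 8. Curvature, and the end of the proof

**Lemma 11.** *Let $W$ be 1-good, let $P$ be unimodular with $\|\log P\|\le R$, and put $V=(I\otimes P^{1/2})W$. Then $\mathcal E_V(\mathbf A)\ge c_R\|\mathbf A\|_F^2$ for all $\mathbf A=B\otimes I+I\otimes A$ with $A,B$ traceless and symmetric.*

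*Proof.* Constants here may depend on $R$. First, $V$ is also 1-good, with a larger $C_1$. Property (G1) follows from Lemma 3(a) and the triangle inequality. For (G2), inequality (7) and $P\preceq e^RI$ give
$$\ell_V(I+ZZ^T)=\ell_W(P+P^{1/2}ZZ^TP^{1/2})-\ell_W(P)\ge\ell_W(I+e^{-R}P^{1/2}ZZ^TP^{1/2}).$$
If $Z$ has rank $r$, the last matrix has log-determinant at least $\log\det(I+ZZ^T)-2Rr$. Now apply (G2) for $W$. The other sign follows by duality.

For symmetric $\mathbf A$ with eigenvalues $a_i$, we have in its eigenbasis
$$\mathcal E_V(\mathbf A)=\sum_{i<j}(\Pi_V)_{ij}^2(a_i-a_j)^2.\tag{13}$$

*The case $B=0$.* Let $E$ be a projection of rank $1\le r\le d/2$. For a large constant $t$, we have $F_V(e^{\pm tE})\ge r$. This follows from (G2) if $r\le\rho d$, and from (G1) otherwise. Adding the two signs cancels the linear term in (2), so $\mathcal E_V(I\otimes E)\ge cr$.

By (13), $\mathcal E_V(I\otimes A)$ is the Dirichlet form of a weighted graph on the $d$ eigenvectors of $A$, with degrees at most $m$. We have just shown that every set of $r\le d/2$ vertices has boundary weight at least $cr$. Cheeger's inequality gives $\mathcal E_V(I\otimes A)\ge\frac{c^2}{2m}\|A\|_F^2$.

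*The general case.* Normalize $\|\mathbf A\|_F^2=M$, and let $\eta$ be a small constant.

If $\|\mathbf A\|_1\le\eta M$, a partial trace gives $\|B\|_1\le\eta m$. The claim then follows from the first case, because $\sqrt{\mathcal E_V}$ is a seminorm dominated by $\|\cdot\|_F$.

Otherwise (G1) gives $F_V(e^{\pm t\mathbf A})\ge2M$ for a large constant $t$. Clip the eigenvalues of $\mathbf A$ to $[-t,t]$, obtaining $\mathbf A'$. Then $\|\mathbf A-\mathbf A'\|_1\le M/t$, so $F_V(e^{\pm t\mathbf A'})\ge M$. By (2) and (13),
$$2M\le t^2e^{2t^2}\mathcal E_V(\mathbf A')\le t^2e^{2t^2}\mathcal E_V(\mathbf A).\qquad∎$$

**Proof of $(*)$ for $\gamma>\gamma_0$.** With probability $1-Ce^{-cd}$, the subspace $W$ is 1-good and $P\mapsto F_W(P)$ has a unimodular minimizer $P^\circ$ with $\|\log P^\circ\|\le R_0$.

Take $R_2=R_0+1$, and take $R_a$ to be a small constant for $a\ge3$. Lemma 11 gives the lower bound in (4) when $P_a=I$ for all $a\ge3$. It persists on all of $\mathcal B$, because
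$$\big|\mathcal E_V(\mathbf A)^{1/2}-\mathcal E_{V'}(\mathbf A)^{1/2}\big|\le2\|\Pi_V-\Pi_{V'}\|\,\|\mathbf A\|_F .$$
The upper bound in (4) is trivial since $\alpha\ge1/m$. Thus $\Pr(\Omega)\ge1-Ce^{-cd}$.

Write $\tilde{\mathbf P}=\tilde B\otimes\tilde P$, where $\tilde B$ collects the modes $a\ge3$. These have $d_a\le m$. Apply Lemma 5 with $u=\eta d$, for a small constant $\eta$. It gives $\|\log\tilde B\|\le C\sqrt{\eta/d}$ outside probability $ke^{-\eta d}$. So the constraints for $a\ge3$ are inactive when $d$ is large.

Over the unimodular ball of radius $R_2$, the matrix $P^\circ$ minimizes $F_W$, while $\tilde P$ minimizes $F_{\tilde W}$ for $\tilde W=(\tilde B^{1/2}\otimes I)W$. Apply (5) to this pair, varying only mode 2 and using curvature only for $W$. With $g=I\otimes\tilde P^{1/2}$,
$$d_{\rm op}(\tilde P,P^\circ)\le C\|\Pi_{g\tilde W}-\Pi_{gW}\|_F\le C\sqrt d\,\|\log\tilde B\|\le C\sqrt\eta<1 .$$
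Hence $\|\log\tilde P\|<R_2$. Since $d\ge\sqrt{\gamma_0N}$, this proves $(*)$. Proposition 4 and Theorem 1 follow. ∎

## 9. Proof of Theorem 2

Put $d=d_2$ and whiten the data by the MLE. The whitened data form a multiple of an orthonormal frame $U$, with span $V$ and $\operatorname{Tr}_{\mathbb R^n}\Pi_V=\frac pdI$. Let $\lambda\le1$ be the largest number such that
$$\mathcal E_V(I\otimes A)\ge\lambda\,\tfrac pd\|A\|_F^2\quad\text{for all traceless symmetric }A.$$

*The spectral gap.* We have $\mathcal E_V(I\otimes A)=\min_B\|(I\otimes A)U-UB\|_F^2$, and the optimal $B$ is traceless and symmetric. So $\lambda$ is the squared sine of the smallest angle between the spaces $\{(I\otimes A)U\}$ and $\{UB\}$, for $A,B$ traceless symmetric. In particular it is symmetric in the two modes.

Castling replaces $V$ by $V^\perp$ and preserves $\mathcal E_V$ on symmetric matrices. Hence it preserves $N\lambda$. In a reduced format, (4) gives $\lambda\ge c$ with the required probability. If a dimension becomes one, then $\lambda=1$. Thus $\lambda\ge c\Delta/N$ in the original format.

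*Descent.* A sweep is an order-preserving, homogeneous map of the second factor, and it fixes $I$. So every normalized iterate $e^A$, with $\operatorname{Tr}A=0$, has $\log\kappa(e^A)\le R$.

Put $\varphi=\frac dpF_V(e^A)$ and $Z=\frac dp\operatorname{Tr}_{\mathbb R^n}\Pi_{(I\otimes e^{A/2})V}$, so that $\operatorname{Tr}Z=d$. By (2) and convexity,
$$\frac\lambda{2+R}\|A\|_F^2\le\varphi\le\operatorname{Tr}(ZA).$$
The next iterate is proportional to $e^{A/2}Z^{-1}e^{A/2}$. Substituting it in $f$ shows that $\varphi$ drops by at least $-\log\det Z$.

Take $s=\lambda/(4+2R)$, so that $s\|A\|\le1/2$. We have $\log\det(Z(I-sA))\le-s\operatorname{Tr}(ZA)$ and $\log\det(I-sA)\ge-s^2\|A\|_F^2$. Therefore
$$-\log\det Z\ge s\operatorname{Tr}(ZA)-s^2\|A\|_F^2\ge s\varphi/2 .$$

Initially $\varphi\le dR$. After $j$ sweeps, $\|A\|_F^2\le(1-s/2)^j\,dR(2+R)/\lambda$. Once $\|A\|_F\le1$, restart this estimate with $R=2$. The two phases give the stated count. ∎

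## References

- [B] R. Bhatia, *Positive Definite Matrices*, Princeton University Press, 2007.
- [BL] Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, *Combinatorica* 26 (2006).
- [DMW] H. Derksen, V. Makam and M. Walter, Maximum likelihood estimation for tensor normal models via castling transforms, arXiv:2011.03849.
- [FORW] C. Franks, R. Oliveira, A. Ramachandran and M. Walter, Near optimal sample complexity for matrix and tensor normal models via geodesic convexity, arXiv:2110.07583.
- [HC] H. He and G. Cheng, Tensor-normal maximum likelihood estimation at the operator-norm sample threshold, arXiv:2608.10488.
- [He] K. He, Global Sinkhorn convergence and spectral stability of matrix scaling, arXiv:2611.08963.
- [M] R. Muirhead, *Aspects of Multivariate Statistical Theory*, Wiley, 1982.
- [RV] M. Rudelson and R. Vershynin, Smallest singular value of a random rectangular matrix, *Comm. Pure Appl. Math.* 62 (2009).
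- [T] D. Topkis, Minimizing a submodular function on a lattice, *Oper. Res.* 26 (1978).
- [V] R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018.
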